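# Lie's second theorem beyond Banach targets: tame groupoids, an exact criterion, and Fréchet counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shaltut proved Lie's second theorem for locally convex Lie groupoids with a Banach target. We prove it for every tame Fréchet target, and we characterize the locally convex targets for which it holds. We also show that it fails for general Fréchet targets, by constructing an abelian Lie group without an exponential function on the space of rapidly decreasing sequences. This answers Milnor's regularity question negatively for Fréchet Lie groups.

## 1. Introduction

We use Bastiani calculus and the conventions of [S1]. Call a locally convex Lie groupoid $\mathcal H$ a **Lie II target** if it has the following property.

> For every locally convex Lie groupoid $\mathcal G$ with connected, simply connected source fibres, every Lie algebroid morphism $\operatorname{Lie}(\mathcal G)\to\operatorname{Lie}(\mathcal H)$ integrates to a unique smooth morphism $\mathcal G\to\mathcal H$.

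### Known results

In finite dimensions, Lie II for groupoids is due to Mackenzie–Xu [MX] and Moerdijk–Mrčun [MM]; see also Crainic–Fernandes [CF]. Milnor [Mi] proved Lie II for homomorphisms into regular Lie groups.

The best result I know for infinite-dimensional groupoids is Shaltut's [S1, Theorem 4.7]: *Banach–Lie groupoids are Lie II targets.* It is stated for groupoids with Hausdorff source fibres, a condition that turns out to be automatic (§2). A version for local Banach groupoids is in [S2]. Both proofs rely on existence and uniqueness for differential equations in Banach spaces.

In the other direction, Han and Saluta [HS] constructed a non-regular Lie group, and a Lie group without an exponential function, on complete locally convex spaces. This settled Problems II.1 and II.2 of [Ne]. Their groups are non-abelian and their model spaces are not metrizable, so they leave the Fréchet case open.

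### New results

**Theorem A.** *Every tame Fréchet Lie groupoid is a Lie II target.*

Tameness is meant in Hamilton's sense and is needed only near the units (Definition 5). Every Banach–Lie groupoid is tame. No solvability of differential equations is assumed.

The proof goes through a criterion valid for all targets. Let $A=\operatorname{Lie}(\mathcal H)$, with anchor $\rho$. A *family of $A$-paths* is a smooth map $a:P\times\mathbb R\to A$, where $P$ is a locally convex manifold, whose base map $\gamma$ satisfies $\partial_t\gamma=\rho(a)$. A *solution* is a smooth map $g:P\times\mathbb R\to\mathcal H$ whose source is independent of $t$ and whose right logarithmic derivative $\delta_tg$ equals $a$. We call $\mathcal H$ **regular** if every family of $A$-paths has a solution.

**Theorem B.** *A locally convex Lie groupoid is a Lie II target if and only if it is regular. Besides the tame groupoids, the following are regular:*

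1. *Lie groupoids with Banach source fibres over an arbitrary locally convex base;*
2. *locally trivial Lie groupoids with Milnor-regular isotropy groups, and action groupoids of Milnor-regular groups;*
3. *current groupoids $C^\infty(K,\mathcal H)$ of regular groupoids, in the sense of §5.*

For Lie groups our notion of regularity is Milnor's (§5). In particular, every tame Fréchet Lie group is Milnor-regular.

Let $E$ be the space of rapidly decreasing real sequences. It is a nuclear, tame Fréchet space, isomorphic to $C^\infty(S^1)$.

**Theorem C.**

1. *There are an abelian Lie group $G$ with underlying manifold $E$ and a vector $v\in\operatorname{Lie}(G)$ that is tangent to no one-parameter subgroup. Hence $G$ is not a Lie II target. Moreover, $G$ and $(E,+)$ are non-isomorphic contractible Lie groups with isomorphic Lie algebras.*
2. *There is a Fréchet Lie groupoid with trivial isotropy groups and Lie algebroid $TE$ that is not a Lie II target.*
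3. *There is a Fréchet Lie groupoid in which every individual algebroid path has a solution, but which is not a Lie II target.*
4. *There is a continuous homomorphism from $G$ to a Fréchet space that is not smooth.*

By (1), tameness of the operations cannot be dropped from Theorem A, even when the model space is tame. By (2), regularity cannot be tested on isotropy groups. By (3), the parameters in its definition are necessary. This differs from Fréchet Lie groups, where existence of solutions implies smooth dependence [Ha, Corollary D].

Parts (1) and (4) also give negative answers to two further classical questions (see [Gl]): whether a simply connected Lie group is determined by its Lie algebra, and whether continuous homomorphisms are smooth.

Part (1) is consistent with the theorem of Michor and Teichmann [MT], which describes the *regular* connected abelian Lie groups as quotients $\mathfrak a/\Gamma$. A remark at the end of [HS, §2] states this description for all connected abelian groups with Mackey-complete model. Part (1) shows that this stronger statement is false.

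The proof of the equivalence in Theorem B follows the path method of [Mi, CF, S1], with Lemmas 1 and 3 replacing uniqueness for Banach differential equations. Theorem A rests on an explicit homotopy formula and Hamilton's Nash–Moser theorem for exact sequences. The proof of Theorem C is elementary.

## 2. Paths and flat pairs

Let $\mathcal H\rightrightarrows N$ be a locally convex Lie groupoid with source $\mathbf s$, target $\mathbf t$, source fibres $\mathcal H_x$ and Lie algebroid $A$. The base is Hausdorff, but $\mathcal H$ need not be.

The source fibres are always Hausdorff. Indeed, $\{(g,h):\mathbf tg=\mathbf th\}$ is closed in $\mathcal H_x\times\mathcal H_x$. Within this set, the diagonal is the preimage of the closed point $1_x$ under $(g,h)\mapsto g^{-1}h$.

For $\xi\in\ker T_g\mathbf s$, let $\omega(\xi)\in A_{\mathbf tg}$ be the right translate of $\xi$ by $g^{-1}$. A *path* is a $C^1$ curve $g$ in $\mathcal H$, defined on an interval, with constant source. Put $\delta g=\omega(\dot g)$. Then $\rho(\delta g)=\frac{d}{dt}\mathbf t g$, and $\delta(gh)=\delta g$ for a constant arrow $h$.

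### Coordinates

Every unit lies in an *adapted chart* $U\times V\subset X\times Y$. Here $X,Y$ are locally convex spaces, $V$ is a convex zero-neighbourhood, $\mathbf s(x,v)=x$ and $1_x=(x,0)$. Such a chart is obtained from a submersion chart by subtracting the unit section. Near the units, define $\tau,m,q$ by

$$
\begin{aligned}
\mathbf t(x,v)&=\tau(x,v),\\
(\tau(x,v),u)\cdot(x,v)&=(x,m(x,v,u)),\\
(x,v')\cdot(x,v)^{-1}&=(\tau(x,v),q(x,v,v')).
\end{aligned}
$$

The operators $R(x,v)=D_3m(x,v,0)$ and $B(x,v)=D_3q(x,v,v)$ are mutually inverse, and equal the identity at $v=0$. Families of operators are always differentiated after being applied to a vector.

The chart identifies $A|_U$ with $U\times Y$. A path $g=(x,c)$ near the units satisfies

$$
\delta g=\Theta(x,c,\dot c),\qquad \Theta(x,v,u):=(\tau(x,v),B(x,v)u).
$$

Note that $\Theta(x,0,u)=(x,u)$. The anchor is $\rho(x,u)=D_2\tau(x,0)u$, and the bracket of constant sections is

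$$
C(x,u,w)=(D_2R(x,0)u)w-(D_2R(x,0)w)u.
$$

A smooth bundle map $\Phi:A\to\tilde A$, written locally as $\Phi(x,u)=(f(x),\phi(x)u)$, is a *Lie algebroid morphism* if $\tilde\rho\circ\Phi=Tf\circ\rho$ and

$$
\phi C(x,u,w)=(D\phi\,\rho(x,u))w-(D\phi\,\rho(x,w))u+\tilde C(f(x),\phi u,\phi w).\tag{1}
$$

By [S1, Lemma 3.9], this is the notion of morphism used in [S1].

**Lemma 1.** *If two paths satisfy $\delta g_1=\delta g_2$, then $g_1^{-1}g_2$ is constant.*

*Proof.* Fix $t_0$ and put $k_i(t)=g_i(t)g_i(t_0)^{-1}$. The curves $k_1,k_2$ have the same target for all $t$, and the same value and velocity at $t_0$. So the curves $(k_1,k_2)$ and $(k_1,k_1)$ in the submanifold $\mathcal H\times_{\mathbf t,\mathbf t}\mathcal H$ have the same velocity at $t_0$. Hence $k_1^{-1}k_2$ has the same velocity there as the constant curve $k_1^{-1}k_1$. Thus

$$
g_1^{-1}g_2=g_1(t_0)^{-1}\,k_1^{-1}k_2\,g_2(t_0)
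$$

has zero velocity at $t_0$. Since $t_0$ was arbitrary, it is constant. ∎

A *flat pair* consists of smooth maps $a,b$ from an open set of the $(s,t)$-plane to $A$, with a common base map $\gamma$, such that

$$
\rho(a)=\partial_t\gamma,\qquad \rho(b)=\partial_s\gamma,\qquad \partial_s\alpha-\partial_t\beta=C(\gamma,\alpha,\beta).\tag{2}
$$

The last identity is required in every adapted chart, where $a=(\gamma,\alpha)$ and $b=(\gamma,\beta)$. The next lemma is the usual Maurer–Cartan equation; compare [S1, Lemma 4.2].

**Lemma 2.** *If $\Gamma(s,t)$ is a smooth map into a source fibre, then $(\delta_t\Gamma,\delta_s\Gamma)$ is flat. Lie algebroid morphisms preserve flat pairs.*

*Proof.* The anchor identities are clear. To check the last identity at a given point, right translate so that $\Gamma=(x,c)$ with $c=0$ at that point. We have $\partial_tc=R(x,c)\alpha$ and $\partial_sc=R(x,c)\beta$. Equality of the mixed partial derivatives of $c$ gives (2).

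For a morphism, the chain rule, (2) and (1) give

$$
\begin{aligned}
\partial_s(\phi\alpha)-\partial_t(\phi\beta)
&=(D\phi\,\rho(b))\alpha-(D\phi\,\rho(a))\beta+\phi C(\gamma,\alpha,\beta)\\
&=\tilde C(f\gamma,\phi\alpha,\phi\beta).\qquad\blacksquare
\end{aligned}
$$

**Lemma 3.** *Let $J$ be an open interval, $\Delta:J\times\mathbb R\to\mathcal H_y$ a smooth map, and $(\delta_t\Delta,b)$ a flat pair. If $b=\delta_s\Delta$ at $t=0$, then $b=\delta_s\Delta$ everywhere.*

*Proof.* Fix $s$ and put $\nu(t)=\delta_s\Delta(s,t)-b(s,t)$. Subtracting the identities (2) for the two flat pairs gives, in coordinates,

$$
\rho(\gamma,\nu)=0,\qquad \dot\nu+C(\gamma,\alpha,\nu)=0.\tag{3}
$$

Linear equations in locally convex spaces need not have unique solutions, so we argue in the tangent groupoid $T\mathcal H\rightrightarrows TN$.

Near any $t_0$, write $\Delta(s,t)\Delta(s,t_0)^{-1}=(x,c(t))$ in an adapted chart. For small $\varepsilon$, and $t$ in a small interval $J_0\ni t_0$, put

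$$
\Gamma(\varepsilon,t)=\bigl(x,\;c(t)+\varepsilon R(x,c(t))\nu(t)\bigr),\qquad (\gamma_\varepsilon,\alpha_\varepsilon)=\delta_t\Gamma .
$$

Then $\delta_\varepsilon\Gamma(0,t)=\nu(t)$. Lemma 2 and (3) show that $\partial_\varepsilon\gamma_\varepsilon$ and $\partial_\varepsilon\alpha_\varepsilon$ vanish at $\varepsilon=0$.

The curve $W(t)=\partial_\varepsilon\Gamma(0,t)$ is a path in $T\mathcal H$. In the tangent chart, the target and division maps of $T\mathcal H$ are $T\tau$ and $Tq$. By symmetry of second derivatives,

$$
\delta W=\bigl((\gamma_\varepsilon,\partial_\varepsilon\gamma_\varepsilon),(\alpha_\varepsilon,\partial_\varepsilon\alpha_\varepsilon)\bigr)\big|_{\varepsilon=0}=((\gamma,0),(\alpha,0)).
$$

This is also the logarithmic derivative of the zero vector field along $\Gamma(0,\cdot)$. By Lemma 1 in $T\mathcal H$, the field $W$ vanishes either everywhere or nowhere on $J_0$, and so does $\nu$. The zero set of $\nu$ is therefore open and closed, and it contains $0$. ∎

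Any solution $g$ can be *normalized* to $g(p,t)g(p,0)^{-1}$, which is a unit at $t=0$. Normalized solutions are unique by Lemma 1.

**Lemma 4.** *If a family of $A$-paths has a solution near each point of $P\times\mathbb R$, then it has a global solution.*

*Proof.* Let $g,g'$ be solutions on $P_0\times J$ and $P_0\times J'$, where $J,J'$ are open intervals containing $t_*$. By Lemma 1, the solution $g'(p,t)g'(p,t_*)^{-1}g(p,t_*)$ agrees with $g$ on the overlap, so the two glue.

Given $p_0$ and $T>0$, finitely many such steps produce a solution on $P_0\times(-T,T)$ for some neighbourhood $P_0$ of $p_0$. The normalizations of these solutions agree on overlaps. ∎

## 3. Lie II is equivalent to regularity

### Regular groupoids are Lie II targets

Let $\mathcal H$ be regular and let $\mathcal G\rightrightarrows M$ have connected, simply connected source fibres. Let $\Phi:\operatorname{Lie}(\mathcal G)\to A$ be a morphism over $f$.

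A *primitive* on an open set $O\subset\mathcal G_x$ is a smooth map $F:O\to\mathcal H$ with constant source such that

$$
\omega\circ TF=\Phi\circ\omega.\tag{4}
$$

In particular $\mathbf t F=f\mathbf t$. By Lemma 1, two primitives on a connected open set differ by right multiplication by a constant arrow.

**Step 1: local primitives.** Let $O\subset\mathcal G_x$ be a chart domain, identified with a convex zero-neighbourhood. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi(0)=0$ and $\chi(1)=1$. Put $\Gamma(p,t)=\chi(t)p$ for $p\in O$. Then $\Phi(\delta_t\Gamma)$ is a family of $A$-paths. Let $\Delta$ be its normalized solution. The unit $\Delta(p,0)$ is independent of $p$, so $\Delta$ maps into one source fibre.

Substitute a smooth curve $p=p(s)$. The pair $(\Phi\delta_t\Gamma,\Phi\delta_s\Gamma)$ is flat by Lemma 2, and both $\Phi\delta_s\Gamma$ and $\delta_s\Delta$ vanish at $t=0$. By Lemma 3 they agree at $t=1$. This says that $F_O:=\Delta(\cdot,1)$ is a primitive.

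**Step 2: global primitives.** Consider the space of germs of primitives with source $f(x)$. Over a set $O$ as in Step 1, it is the disjoint union of the sheets $F_O\cdot h$, where $h$ runs through the arrows from $f(x)$ to $\mathbf sF_O$. So it is a covering space of $\mathcal G_x$.

The manifold $\mathcal G_x$ is connected and simply connected. Hence, for $O\ni1_x$, the germ of $F_O\cdot F_O(1_x)^{-1}$ at $1_x$ extends to all of $\mathcal G_x$. We obtain a unique primitive $F_x$ on $\mathcal G_x$ with $F_x(1_x)=1_{f(x)}$. Define $F$ by $F|_{\mathcal G_x}=F_x$.

**Step 3: multiplicativity.** For an arrow $g$ from $x$ to $y$, the map $h\mapsto F(hg)F(g)^{-1}$ is a primitive on $\mathcal G_y$ that sends $1_y$ to $1_{f(y)}$. It therefore equals $F_y$. So $F$ is a groupoid morphism.

**Step 4: smoothness.** In an adapted chart $U\times V$ of $\mathcal G$, carry out Step 1 with $P=U\times V$ and $\Gamma(x,v,t)=(x,\chi(t)v)$. For each $x$, the smooth map $\Delta(\cdot,\cdot,1)$ restricts to a primitive on $\{x\}\times V$ sending $1_x$ to $1_{f(x)}$. So it equals $F$, and $F$ is smooth near all units.

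Let $\mathcal D$ be the open set of arrows near which $F$ is smooth. It is closed under inversion. For composable $h,g\in\mathcal D$, choose a local section $\sigma$ of $\mathbf s$ through $g$. For $k$ near $hg$,

$$
F(k)=F\bigl(k\,\sigma(\mathbf sk)^{-1}\bigr)\,F(\sigma(\mathbf sk)),
$$

so $hg\in\mathcal D$. Thus $\mathcal D$ is an open subgroupoid containing all units. Its cosets partition each connected source fibre into open sets, so $\mathcal D=\mathcal G$.

At the units, (4) says $\operatorname{Lie}(F)=\Phi$. Any smooth morphism integrating $\Phi$ satisfies (4), and hence equals $F$.

### Lie II targets are regular

Let $a:P\times\mathbb R\to A$ be a family of $A$-paths. Let $\mathcal G=P\times\mathbb R\times\mathbb R$, where $(p,t,t')$ is an arrow from $(p,t')$ to $(p,t)$. Its source fibres are lines, and its algebroid is the line bundle spanned by $\partial_t$.

The bundle map $\partial_t\mapsto a$ respects anchors. It also satisfies (1), because both sides of (1) are alternating bilinear maps on a line. If $F$ integrates this morphism, then $g(p,t)=F(p,t,0)$ is a solution. This proves the equivalence in Theorem B. ∎

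## 4. Tame groupoids are regular

We recall the terminology of [H2]. A *graded* Fréchet space has a fixed increasing sequence of defining seminorms. A continuous map $f$ is *tame* if near each point it satisfies estimates $\|f(u)\|_n\le C_n(1+\|u\|_{n+r})$ for all $n\ge n_0$, for some $r$ and $n_0$. It is *smooth tame* if it is smooth and it and all its derivatives are tame. Such maps are closed under composition.

For a Banach space $Z$, let $\Sigma(Z)$ be the space of sequences in $Z$ for which all norms $\sum_ke^{nk}\|z_k\|$ are finite. A *tame space* is a tame direct summand of some $\Sigma(Z)$.

**Definition 5.** A Lie groupoid is *tame* if every unit lies in an adapted chart in which $X,Y$ are tame spaces and $\tau,m,q$ are smooth tame near that unit.

This holds if the arrows and objects form tame manifolds, the structure maps are smooth tame, and $\mathbf s$ is a projection in suitable tame charts. It holds for Banach–Lie groupoids because continuous maps into Banach spaces are locally bounded.

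We use the Nash–Moser theorem for exact sequences ([H1]; [H2, Part III, Theorem 3.1.1]; see also [Ma, Theorem A.2.2]).

**Theorem (Hamilton).** *Let $E_0,E_1,E_2$ be tame spaces, and let $\mathcal U\subset E_0$ and $\mathcal V\subset E_1$ be open. Let $\mathcal P:\mathcal U\to\mathcal V$ and $\mathcal Q:\mathcal V\to E_2$ be smooth tame, with $\mathcal Q\circ\mathcal P=0$. Suppose there are smooth tame maps $H_1:\mathcal U\times E_1\to E_0$ and $H_2:\mathcal U\times E_2\to E_1$, linear in the second variable, such that*

$$
D\mathcal P(u)H_1(u)+H_2(u)D\mathcal Q(\mathcal Pu)=\mathrm{id}_{E_1}\qquad(u\in\mathcal U).\tag{5}
$$

*Then for each $u_0\in\mathcal U$ there are a neighbourhood $\mathcal V'$ of $\mathcal Pu_0$ and a smooth tame map $S:\mathcal V'\to\mathcal U$ such that $\mathcal P(Sy)=y$ whenever $\mathcal Qy=0$.*

We apply this to spaces of $C^1$ and $C^0$ curves. Smooth curves would be unsuitable, since the tame estimates for the derivatives of the structure maps need not be uniform in the order of the derivative.

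**Lemma 6.** *Let $K$ be compact, and grade $C(K,Y)$ by $\sup_{t\in K}\|u(t)\|_n$. If $Y$ is tame, so is $C(K,Y)$. If $f:O\to Y'$ is smooth tame on an open set $O\subset Y$, so is $f_*:C(K,O)\to C(K,Y')$, $u\mapsto f\circ u$.*

*Proof.* For $u\in C(K,\Sigma(Z))$ we have

$$
\sup_t\|u(t)\|_n\le\sum_ke^{nk}\sup_t\|u_k(t)\|\le\Bigl(\sum_ke^{-k}\Bigr)\sup_t\|u(t)\|_{n+1}.
$$

So $C(K,\Sigma(Z))$ is tamely isomorphic to $\Sigma(C(K,Z))$. Passing to tame direct summands proves the first claim.

It is standard that $f_*$ is smooth, with $D^d(f_*)=(D^df)_*$ [GN]. Given $u$, cover the compact set $u(K)$ by finitely many open sets on which $f$ has tame estimates. Then $f$ has a common tame estimate on their union $O'$. Taking suprema gives a tame estimate for $f_*$ on the neighbourhood $C(K,O')$ of $u$. The same argument applies to each $D^df$. ∎

Let $I=[0,1]$. We make $C^1(I,Y)$ a tame space through the isomorphism $c\mapsto(c(0),\dot c)$ onto $Y\times C(I,Y)$.

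### Proof of Theorem A

By §3, it suffices to show that a tame groupoid $\mathcal H$ is regular. Fix a chart as in Definition 5 around a unit $(x_0,0)$.

**Step 1: the complex.** Define

$$
\mathcal P(x,c)=\Theta(x,c,\dot c),\qquad \mathcal Q(\gamma,\alpha)=\dot\gamma-\rho(\gamma,\alpha),
$$

and put

$$
\begin{aligned}
E_0&=X\times\{c\in C^1(I,Y):c(0)=0\},\\
E_1&=C^1(I,X)\times C(I,Y),\qquad E_2=C(I,X).
\end{aligned}
$$

The map $\mathcal P$ is defined for $x$ near $x_0$ and all uniformly small $c\in C^1(I,Y)$, whether or not $c(0)=0$. The map $\mathcal Q$ is defined on the open set $\mathcal V\subset E_1$ where $\gamma$ is uniformly near $x_0$. Both are smooth tame by Lemma 6. Since $\mathcal P$ is the logarithmic derivative, $\mathcal Q\circ\mathcal P=0$.

Let $\mathcal U\subset E_0$ consist of the pairs with $x\in U'$ and $c(I)\subset V'$. We choose the open neighbourhoods $U'\ni x_0$ and $V'\ni0$ so small that the finitely many compositions below stay where $\tau,m,q$ are smooth tame. No bound on $\dot c$ is needed, since it enters only through linear arguments.

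**Step 2: right invariance.** Put $\Lambda(x,v,u)=D_2q(x,0,v)u$. The identities $q(x,v,v)=0$ and $q(x,0,v)=v$ give

$$
\Lambda(x,0,u)=-u.\tag{6}
$$

For a constant $v$, right invariance of $\delta$ says

$$
\mathcal P(\tau(x,v),q(x,v,c))=\mathcal P(x,c),\qquad \mathcal P(\tau(x,v),\kappa)=\mathcal P(x,m(x,v,\kappa)).
$$

Differentiate the first identity in $v$ at $0$, and the second in $\kappa$:

$$
D\mathcal P(x,c)\bigl(\rho(x,u),\Lambda(x,c,u)\bigr)=0,\tag{7}
$$

$$
D\mathcal P(\tau(x,v),\kappa)(0,y)=D\mathcal P(x,m(x,v,\kappa))\bigl(0,D_3m(x,v,\kappa)y\bigr).\tag{8}
$$

**Step 3: the homotopy formula.** Fix $(x,c)\in\mathcal U$. Write $g=(x,c)$ and $(\gamma,\alpha)=\mathcal P(x,c)$. Put

$$
\kappa_s(t)=q(x,c(s),c(t)),\qquad\text{so that}\qquad g(t)g(s)^{-1}=(\gamma(s),\kappa_s(t)).
$$

The map $s\mapsto\kappa_s$ is a $C^1$ curve in $C^1(I,Y)$. It satisfies $\kappa_0=c$, $\kappa_t(t)=0$ and $m(x,c(s),\kappa_s)=c$. Also $\kappa_{s'}(t)=q(\gamma(s),\kappa_s(s'),\kappa_s(t))$. Differentiating this at $s'=s$ gives

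$$
\partial_s\kappa_s=\Lambda(\gamma(s),\kappa_s,\alpha(s)).\tag{9}
$$

Let $(w,\beta)\in E_1$. Put $\gamma_\varepsilon=\gamma+\varepsilon w$, $\alpha_\varepsilon=\alpha+\varepsilon\beta$ and $e=D\mathcal Q(\gamma,\alpha)(w,\beta)$. For small $\varepsilon$, consider

$$
Z(\varepsilon,s)=\mathcal P(\gamma_\varepsilon(s),\kappa_s)\in E_1.
$$

Differentiate in $s$ using (9), and subtract (7) evaluated at $(\gamma_\varepsilon(s),\kappa_s,\alpha_\varepsilon(s))$. This gives

$$
\partial_sZ=D\mathcal P(\gamma_\varepsilon(s),\kappa_s)\Bigl(\mathcal Q(\gamma_\varepsilon,\alpha_\varepsilon)(s),\ \Lambda(\gamma(s),\kappa_s,\alpha(s))-\Lambda(\gamma_\varepsilon(s),\kappa_s,\alpha_\varepsilon(s))\Bigr).
$$

The vector in the large parentheses vanishes at $\varepsilon=0$. Define

$$
\begin{aligned}
z_s&=\partial_\varepsilon Z(0,s)=D\mathcal P(\gamma(s),\kappa_s)(w(s),0),\\
y_s&=-D\Lambda(\gamma(s),\kappa_s,\alpha(s))\,(w(s),0,\beta(s)),\\
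\eta_s&=D_3m(x,c(s),\kappa_s)\,y_s .
\end{aligned}
$$

Now differentiate the formula for $\partial_sZ$ at $\varepsilon=0$. The mixed derivatives of $Z$ agree, by the chain rule and the symmetry of $D^2\mathcal P$. Using (8), we obtain

$$
\begin{aligned}
\partial_sz_s&=D\mathcal P(\gamma(s),\kappa_s)(e(s),y_s)\\
&=D\mathcal P(\gamma(s),\kappa_s)(e(s),0)+D\mathcal P(x,c)(0,\eta_s).
\end{aligned}\tag{10}
$$

We will evaluate (10) at $t$ and integrate over $0\le s\le t$. With a dot denoting $\partial_t$, define

$$
h(t)=\int_0^t\eta_s(t)\,ds,\qquad H_1(x,c)(w,\beta)=(w(0),h),
$$

$$
(H_2(x,c)e)(t)=\int_0^tD_1\Theta\bigl(\gamma(s),\kappa_s(t),\dot\kappa_s(t)\bigr)e(s)\,ds\qquad(e\in E_2).
$$

We have $z_0=D\mathcal P(x,c)(w(0),0)$. Since $\kappa_t(t)=0$ and $\Theta(x,0,u)=(x,u)$, we also have $z_t(t)=(w(t),0)$. By (6), $y_t(t)=\beta(t)$, so $\eta_t(t)=R(x,c(t))\beta(t)$. Next,

$$
D\mathcal P(x,c)(0,h)=D_2\Theta(x,c,\dot c)h+(0,B(x,c)\dot h),\qquad \dot h(t)=\eta_t(t)+\int_0^t\dot\eta_s(t)\,ds.
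$$

As $B=R^{-1}$, it follows that

$$
\int_0^tD\mathcal P(x,c)(0,\eta_s)(t)\,ds=D\mathcal P(x,c)(0,h)(t)-(0,\beta(t)).
$$

The integral of (10) therefore reads

$$
(w,\beta)=D\mathcal P(x,c)(w(0),h)+H_2(x,c)e.
$$

This is (5).

**Step 4: $H_1$ and $H_2$ are smooth tame.** The curve $h$ and the first component of $H_2e$ have the form

$$
t\mapsto\int_0^t\Psi(c(t),\xi(s))\,ds.
$$

Here $\Psi$ is smooth tame, being composed of $\tau,m,q$ and their derivatives, and $\xi$ is a tuple of entries from $x,c,\dot c,w,\beta,e$. Such a curve vanishes at $0$ and has the continuous derivative

$$
\Psi(c(t),\xi(t))+\int_0^tD_1\Psi(c(t),\xi(s))\dot c(t)\,ds.
$$

The second component of $H_2e$, which only has to be continuous, has the form $\int_0^t\Psi'(c(t),\dot c(t),\xi(s))\,ds$ with $\Psi'$ smooth tame.

These last two expressions are composed of superposition maps as in Lemma 6, with $K=I$ or $I^2$, and tame linear maps. The linear maps are differentiation and inclusion $C^1\to C^0$, inclusion of constants, pullback along the projections $I^2\to I$, and $k\mapsto\int_0^tk(t,s)\,ds$. Hence $H_1$ and $H_2$ are smooth tame with values in $E_0$ and $E_1$.

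Hamilton's theorem now gives a map $S$ near $\mathcal P(x_0,0)$, which is the constant curve $(x_0,0)$.

**Step 5: local solutions.** Let $a$ be a family of $A$-paths and let $(p_0,t_0)\in P\times\mathbb R$. Apply the above at its base point $x_0$, and write $a=(\gamma,\alpha)$ near $(p_0,t_0)$. Put

$$
a_{p,r}(t)=\bigl(\gamma(p,t_0+rt),\ r\alpha(p,t_0+rt)\bigr),\qquad t\in I.
$$

By the exponential law, $(p,r)\mapsto a_{p,r}\in E_1$ is smooth near $(p_0,0)$. Moreover $a_{p_0,0}=(x_0,0)$ and $\mathcal Q(a_{p,r})=0$. So for $(p,r)$ near $(p_0,0)$, the path $g_{p,r}=S(a_{p,r})$ starts at a unit and satisfies $\delta g_{p,r}=a_{p,r}$.

Define the smooth map $g(p,t_0+r)=g_{p,r}(1)$. Its source is $\gamma(p,t_0)$. For $\theta\in I$, Lemma 1 gives $g_{p,\theta r}(t)=g_{p,r}(\theta t)$, so

$$
g(p,t_0+\theta r)=g_{p,r}(\theta).
$$

Differentiating in $\theta$ for $r\neq0$ shows that $\delta_tg=a$ near $(p_0,t_0)$. By Lemma 4, $\mathcal H$ is regular. ∎

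## 5. Further regular groupoids

We prove assertions (1)–(3) of Theorem B.

**(1) Banach source fibres.** We use the following standard fact [GN, §2.4]. A smooth differential equation in a Banach space, with parameters in a locally convex space, has unique local solutions, and they depend smoothly on all data.

Write a family of $A$-paths as $(\gamma,\alpha)$ in an adapted chart near $(p_0,t_0)$, and suppress $p$. Since $Y$ is Banach, we can solve

$$
\partial_tc=R(x,c)\alpha(t),\qquad c|_{t=s}=0,
$$

for $(p,x,s,t)$ near $(p_0,\gamma(p_0,t_0),t_0,t_0)$. Put $k_{t,s}(x)=(x,c)$ and $\varphi_{t,s}=\mathbf t\circ k_{t,s}$. Then $\delta_tk_{t,s}(x)=(\varphi_{t,s}(x),\alpha(t))$.

It remains to identify the base curve, without using a uniqueness theorem in $X$. Right invariance and uniqueness in $Y$ give

$$
k_{t,s}(\varphi_{s,r}(x))\,k_{s,r}(x)=k_{t,r}(x),
$$

so $\varphi_{t,s}\circ\varphi_{s,r}=\varphi_{t,r}$. Differentiating in $s$ at $s=r$ yields

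$$
(\partial_s\varphi_{t,s})(x)+D\varphi_{t,s}(x)\,\rho(x,\alpha(s))=0.
$$

Hence $s\mapsto\varphi_{t,s}(\gamma(s))$ is constant, and $\gamma(t)=\varphi_{t,t_0}(\gamma(t_0))$. So $k_{t,t_0}(\gamma(t_0))$ is a local solution, and Lemma 4 applies.

**(2) Regular groups.** A Lie group $K$ with Lie algebra $\mathfrak k$ is *Milnor-regular* if each $\alpha\in C^\infty(I,\mathfrak k)$ equals $\delta k$ for a smooth $k$ with $k(0)=1$, and $\operatorname{evol}(\alpha)=k(1)$ is smooth in $\alpha$. In that case, for a smooth family $\alpha$, the map

$$
k(p,t_0+r)=\operatorname{evol}\bigl(t\mapsto r\alpha(p,t_0+rt)\bigr)
$$

is a solution, by the argument of Step 5.

In a trivial groupoid $U\times K\times U$, the family $(\partial_t\gamma,\alpha)$ then has the solution $(\gamma(t),k(t),\gamma(t_0))$. Lemma 4 extends this to locally trivial groupoids. In an action groupoid, the condition $\partial_t\gamma=\alpha\cdot\gamma$ gives $\partial_t(k^{-1}\cdot\gamma)=0$. So the arrow $k(t)$ with source $\gamma(t_0)$ is a solution.

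Conversely, a Lie group that is regular in our sense is Milnor-regular. Take $P=C^\infty(I,\mathfrak k)$, $\theta=\sin^2$ and $a(p,t)=\theta'(t)p(\theta(t))$, with normalized solution $g$. The continuous curve $k_p=g(p,\cdot)\circ(\theta|_{[0,\pi/2]})^{-1}$ solves $\delta k_p=p$ on $(0,1)$. By this equation its derivative extends continuously to $I$, so it is $C^1$, and hence smooth, on $I$. Finally, $k_p(1)=g(p,\pi/2)$ is smooth in $p$.

**(3) Current groupoids.** Let $K$ be a compact manifold. By a *current groupoid* we mean $C^\infty(K,\mathcal H)$ with pointwise operations and a Lie groupoid structure having two properties:

- a map $P\to C^\infty(K,\mathcal H)$ is smooth exactly when its adjoint $P\times K\to\mathcal H$ is smooth;
- the tangent maps $T\mathrm{ev}_k$ of the evaluations separate tangent vectors.

The current groupoids of smooth maps in [AGS] have these properties.

Let $a$ be a family of algebroid paths for the current groupoid. Evaluation is smooth and each $\mathrm{ev}_k$ is a groupoid morphism. So $(p,k,t)\mapsto T\mathrm{ev}_k(a(p,t))$ is a family of $A$-paths parametrized by $P\times K$. A solution of this family defines a smooth map $g:P\times\mathbb R\to C^\infty(K,\mathcal H)$ with $T\mathrm{ev}_k(\delta_tg)=T\mathrm{ev}_k(a)$ for all $k$. Hence $\delta_tg=a$. ∎

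## 6. Fréchet counterexamples

Let

$$
E=\Bigl\{y\in\mathbb R^{\mathbb N}:\ \|y\|_k=\sum_{n\ge1}n^k|y_n|<\infty\ \text{ for all }k\ge0\Bigr\}.
$$

We write each additive group $\mathbb R^j$ in nonlinear coordinates, and place these groups on disjoint blocks of coordinates of $E$. A real parameter $\lambda$ is included for use in part (3).

### The blocks

Put $\epsilon_i=8^{-i}$. Choose smooth functions $\sigma_i:\mathbb R\to[-2\epsilon_i,2\epsilon_i]$ with $\sigma_i(t)=t$ for $|t|\le\epsilon_i$. Let $b_j:\mathbb R\to[0,1]$, $j\ge1$, be any smooth functions.

Fix $j$ and $\lambda$, and write $b=b_j(\lambda)$. For $y\in\mathbb R^j$, define $z,u\in\mathbb R^j$ by $u_j=z_j=y_j$ and

$$
z_i=y_i+b\,\sigma_i(z_{i+1}),\qquad u_i=z_i-b\,z_{i+1}\qquad(i<j).
$$

The map $y\mapsto z$ is a diffeomorphism, with inverse $y_i=z_i-b\sigma_i(z_{i+1})$. The map $z\mapsto u$ is a linear isomorphism. So $L^j_\lambda:y\mapsto u$ is a diffeomorphism fixing $0$.

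Define $y\ominus y'=(L^j_\lambda)^{-1}(L^j_\lambda y-L^j_\lambda y')$. Its $z$-coordinates are $z-z'$. Therefore

$$
(L^j_\lambda y)_i=y_i+\mu_{ij},\qquad (y\ominus y')_i=y_i-y_i'+\nu_{ij},
$$

where $\mu_{jj}=\nu_{jj}=0$ and, for $i<j$,

$$
\begin{aligned}
\mu_{ij}&=b\bigl(\sigma_i(z_{i+1})-z_{i+1}\bigr),\\
\nu_{ij}&=b\bigl(\sigma_i(z_{i+1})-\sigma_i(z'_{i+1})-\sigma_i(z_{i+1}-z'_{i+1})\bigr).
\end{aligned}
$$

For $i<j$ we have the following three facts.

**(a)** The functions $\mu_{ij},\nu_{ij}$ are smooth, and depend only on $\lambda$ and the coordinates $y_l,y'_l$ with $l>i$.

**(b)** They vanish if $|y_{i+1}|,|y'_{i+1}|\le2\epsilon_{i+1}$, *whatever the other coordinates are*. Indeed, in that case $|z_{i+1}|,|z'_{i+1}|\le4\epsilon_{i+1}=\epsilon_i/2$.

**(c)** If $b=1$ and $L^j_\lambda y=(0,\dots,0,1)$, then $z=(1,\dots,1)$. Hence $y_1=1-\sigma_1(1)\ge3/4$.

### Placing the blocks in $E$

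We will choose distinct integers $n_{ij}\ge2$ for $1\le i\le j$. For a sequence $y$, put $y_{ij}=n_{ij}^{\,i}\,y_{n_{ij}}$, and call $(y_{1j},\dots,y_{jj})$ its $j$-th block. Let $e_{ij}$ be $n_{ij}^{-i}$ times the $n_{ij}$-th unit vector. Then

$$
\|e_{ij}\|_k=n_{ij}^{\,k-i},\qquad |y_{ij}|\le n_{ij}^{\,i-k}\|y\|_k.\tag{11}
$$

Give $W=\mathbb R\times E\times E$ the norms $\|(\lambda,y,y')\|_k=|\lambda|+\|y\|_k+\|y'\|_k$. We regard $\mu_{ij}$ and $\nu_{ij}$ as functions on $W$, through the $j$-th blocks.

Choose the integers block by block. Within block $j$, choose them in the order $i=j,j-1,\dots,1$, each larger than all earlier ones. By (a), the functions $\mu_{ij},\nu_{ij}$ on $W$ are already determined when $n_{ij}$ is to be chosen. Each is a smooth function of finitely many coordinates. So there is a constant $K_{ij}$ such that, for $f=\mu_{ij}$ and $f=\nu_{ij}$,

$$
|D^df(\xi)(h_1,\dots,h_d)|\le K_{ij}\prod_{l=1}^d\|h_l\|_0\qquad(0\le d\le j,\ \|\xi\|_0\le j).
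$$

We require

$$
n_{ij}\ge j\,2^jK_{ij}.\tag{12}
$$

**Lemma 7.** *The series $\sum_j\sum_{i<j}\mu_{ij}e_{ij}$ and $\sum_j\sum_{i<j}\nu_{ij}e_{ij}$ define smooth maps $W\to E$.*

*Proof.* Fix $k,d\ge0$ and $r>0$, and work on the open set $\|\xi\|_{k+2}<r$.

For $i\le k$, (11) gives $|y_{i+1,j}|,|y'_{i+1,j}|\le r/n_{i+1,j}$. This bound tends to $0$ as $j\to\infty$. By (b), all terms with $i\le k$ vanish identically on our open set once $j$ is large.

For $i>k$, we have $\|e_{ij}\|_k\le1/n_{ij}$. If $j\ge\max(d,r)$, then by (12) the $d$-th derivatives of these terms in block $j$ have total $\|\cdot\|_k$-norm at most $2^{-j}\prod_l\|h_l\|_0$.

So, for all $d$ and $k$, the series of $d$-th derivatives is locally uniformly Cauchy on $W\times W^d$ for the norm $\|\cdot\|_k$. Since $E$ is complete, each such series converges to a continuous $E$-valued map, uniformly on compact sets. Termwise integration along segments shows that these maps are the successive derivatives of the sum. ∎

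Let $L_\lambda$ be the bijection of $\mathbb R^{\mathbb N}$ that acts as $L^j_\lambda$ on block $j$, for every $j$, and fixes the remaining coordinates. Then

$$
y\oplus_\lambda y'=L_\lambda^{-1}(L_\lambda y+L_\lambda y')
$$

is an abelian group law on $\mathbb R^{\mathbb N}$ with neutral element $0$. For $y,y'\in E$,

$$
L_\lambda y=y+\sum\mu_{ij}e_{ij},\qquad y\ominus_\lambda y'=y-y'+\sum\nu_{ij}e_{ij}.
$$

By Lemma 7, $E$ is a subgroup, and its operations are jointly smooth in $(\lambda,y,y')$. Thus $G_\lambda=(E,\oplus_\lambda)$ is an abelian Lie group, and

$$
L_\lambda:G_\lambda\to(E,+)
$$

is an injective smooth homomorphism. Each $\mu_{ij}$ vanishes near $y=0$, so $DL_\lambda(0)=\mathrm{id}$.

Finally, put $v=\sum_je_{jj}$. It lies in $E$, because $\|v\|_k=\sum_jn_{jj}^{\,k-j}<\infty$. Its $j$-th block is $(0,\dots,0,1)$.

### Proof of Theorem C

For (1), (2) and (4), take all $b_j\equiv1$ and write $G,L$ for $G_\lambda,L_\lambda$.

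**(1)** By (c), the sequence $y=L^{-1}v$ has $y_{1j}\ge3/4$ for all $j\ge2$. So $\|y\|_1\ge\sum_j|y_{1j}|=\infty$, and

$$
v\notin L(E).\tag{13}
$$

Suppose $c:\mathbb R\to G$ were a smooth homomorphism with $\dot c(0)=v$. Then $L\circ c$ would be a smooth additive map with derivative $v$ at $0$. This gives $L(c(1))=v$, contradicting (13).

So the Lie algebra homomorphism $\mathbb R\to\operatorname{Lie}(G)$, $1\mapsto v$, does not integrate. Both $G$ and $(E,+)$ have the abelian Lie algebra $E$. Only the second has an exponential function, so they are not isomorphic as Lie groups.

**(2)** Let $G$ act on $E$ by $y\cdot x=x+Ly$. The action is smooth, and it is free because $L$ is injective. Its action groupoid has a global adapted chart with $\tau(x,y)=x+Ly$ and $m(x,y,u)=u\oplus y$. Hence $\rho(x,u)=u$, and $C=0$ because $m$ is symmetric in $y$ and $u$. So its Lie algebroid is $TE$.

The pair groupoid $E\times E$ also has algebroid $TE$, and its source fibres are contractible. A morphism from it integrating $\mathrm{id}_{TE}$ would produce an arrow from $0$ to $v$ in the action groupoid. By (13), there is no such arrow.

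**(3)** Now choose the $b_j$ with pairwise disjoint supports and $b_j(1/j)=1$. The groups $G_\lambda$ form a Lie groupoid $\mathbb R\times E\rightrightarrows\mathbb R$ with $\mathbf s=\mathbf t$.

For each $\lambda$, the map $L_\lambda$ changes at most one block. So it is a Lie group isomorphism $G_\lambda\cong(E,+)$. The anchor is zero, so every algebroid path $\alpha$ stays over one point $\lambda$. It has the solution $L_\lambda^{-1}\bigl(\int_0^t\alpha\bigr)$.

By Lemma 1, a normalized solution of the family $a(\lambda,t)=(\lambda,v)$ would have to be $(\lambda,L_\lambda^{-1}(tv))$. But (c) and (11) give

$$
\|L_{1/j}^{-1}v\|_2\ge\tfrac34\,n_{1j}\longrightarrow\infty .
$$

So this map is discontinuous at $(\lambda,t)=(0,1)$. The groupoid is not regular, and by Theorem B it is not a Lie II target.

**(4)** Put $\ell(u)=\bigl(\sum_{i\le j}u_{ij}\bigr)_{j\ge1}$ and $E'=\{u\in E:\ell(u)\in c_0\}$. With the graph topology, $E'$ is a closed subspace of $E\times c_0$, hence a Fréchet space.

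Interpret block coordinates with first index larger than $j$ as zero. For $i\ge1$, define

$$
\ell^{(i)}(y)=\Bigl(y_{ij}+\sum_{l<i}(Ly)_{lj}\Bigr)_{j\ge1}.
$$

Since $\sum_j|u_{lj}|\le\|u\|_l$, each $\ell^{(i)}:E\to c_0$ is continuous. In a block with $j\ge i$, the sum $\sum_{l\ge i}(Ly)_{lj}$ telescopes to $z_i$, which differs from $y_{ij}$ by at most $2\epsilon_i$. Hence

$$
\|\ell(Ly)-\ell^{(i)}(y)\|_\infty\le2\epsilon_i\qquad(y\in E).
$$

So $\ell\circ L$ is a uniform limit of continuous maps into $c_0$. Thus $L:G\to(E',+)$ is a continuous homomorphism.

If it were smooth, its derivative at $0$ in the direction $v$ would lie in $E'$. Composing with the inclusion $E'\to E$ shows that this derivative would be $v$. But $\ell(v)=(1,1,\dots)\notin c_0$. ∎
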